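\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Rem}[Lem]{Remark}

\newcommand{\C}{\mathcal C}
\renewcommand{\O}{\mathcal O}
\renewcommand{\L}{\mathcal L}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Abel's theorem for nodal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
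\maketitle

\begin{abstract}
\noindent
We prove a form of Abel's theorem for smoothings of arbitrary nodal curves. The dimension of a fiber of the Abel map is replaced by the largest nonzero power of the hyperplane class in the cohomology of a tube around the fiber. Over a line bundle this exponent is the rank of the complete limit linear series. Over a component of the N\'eron model it is the Baker--Norine rank. There is no restriction on the dual graph, the degree or the characteristic, and the series need not be smoothable.
\end{abstract}

\section{Introduction}

\subsection{History}

On a smooth curve, the fiber of the Abel map over a line bundle $L$ is the projective space $|L|$. In particular the rank of $L$ can be read from the fiber. One of the main reasons to extend Abel maps to nodal curves is the hope of reading the theory of limit linear series from their fibers in the same way.

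The extension problem is now well understood. Abreu, Coelho and Pacini \cite{ACP} resolved the Abel maps of all degrees for curves with two components, with values in Esteves' compactified Jacobian \cite{E}. Toric resolutions for arbitrary nodal curves were given in \cite{AP} and \cite{AAP}. The relation between the fibers and degenerations of linear series was left as a problem in \cite{ACP}.

The closest result is due to Esteves and Osserman \cite{EO}, for two components meeting at one point. They attach to an exact limit linear series a subscheme of a fiber of the Abel map, and show that it has the Hilbert polynomial of the diagonal in $\PP^r\times\PP^r$. With more components, the linked projective space of an exact linked net has the Chow class of the diagonal \cite{ES}. These results start from a series with good properties. They do not recover a rank from the fiber, and the dimension of the fiber does not do so: see Remark~\ref{rem:dim}.

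A second notion of rank for nodal curves is the one that Baker and Norine \cite{BN} defined on the dual graph. It bounds the ranks of line bundles on the generic fiber from above \cite{Ba}. Caporaso \cite{Ca} asked for its algebro-geometric meaning and proposed an invariant built from dimensions of spaces of sections. That invariant can be strictly smaller \cite{CLM}.

We show that both ranks are values of a single cohomological invariant of the Abel map.

\subsection{Main results}

Let $\C\to B$ be a smoothing of a nodal curve $C$ with components $C_v$, $v\in V$. Let $X$ be the geometric generic fiber, and let $\alpha\colon X^d\to\Pic^d_X$ be the Abel map. Let $h$ be the class of the divisor of $d$-tuples containing a given point of $X$. It corresponds to the hyperplane class on every linear system. For a subset $Y$ of the Berkovich space of $X^d$, put
\[
\ind(Y):=\max\{p \;:\; h^p\neq 0 \text{ in } H^{2p}(Y,\ZZ/\ell)\},\qquad \ind(\emptyset):=-1 .
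\]
If $Y$ is a fiber of $\alpha$, then $\ind(Y)$ is its dimension.

Let $L$ be a line bundle of degree $d$ on $C$. Its \emph{twists} are the line bundles $L_f:=L\otimes\O_\C(\sum f(v)C_v)|_C$ for $f\in\ZZ^V$. Its \emph{limit rank} is
\[
r(L):=\min_{f\in\ZZ^V}h^0(C,L_f)-1 .
\]
The inequality $r(L)\ge r$ is the condition on which Osserman's limit linear series \cite{O} are based, applied to the complete series. For two components meeting at one point, it says exactly that $L$ underlies a limit $\mathfrak g^r_d$ in the sense of Eisenbud and Harris \cite{EH}.

Let $Y_L$ be the set of $d$-tuples whose line bundle specializes to $L$. It is the tube around the fiber over $L$ of any resolution of the Abel map.

\begin{thmA}
For all but finitely many primes $\ell$, we have $\ind(Y_L)=r(L)$.
\end{thmA}

The line bundle $L$ need not be a limit of line bundles with $r(L)+1$ sections. Theorem A says that the nearby fibers carry the cohomology classes of $\PP^{r(L)}$ all the same.

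It also gives a criterion on the actual fiber of a resolved Abel map. We have $r(L)\ge p$ if and only if this fiber carries a homology class with the multidegree of the small diagonal in $(\PP^p)^V$; see Corollary~\ref{cor:special}. At the level of homology, this extends the theorem of Esteves and Osserman to all nodal curves and supplies a converse.

Now let $\Gamma$ be the metric dual graph of $C$, and let $\delta$ be a divisor class of degree $d$ on $\Gamma$, of rank $r(\delta)$. Let $Y_\delta$ be the set of $d$-tuples whose retraction to $\Gamma$ lies in $\delta$. The classes supported on vertices index the components of the special fiber of the N\'eron model of $\Pic^d$. For such a class, $Y_\delta$ is the inverse image under $\alpha$ of the tube around that component \cite{BR}.

\begin{thmB}
For every prime $\ell>d$ different from the characteristic, we have $\ind(Y_\delta)=r(\delta)$.
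\end{thmB}

Thus Baker's specialization inequality reflects the inclusion $Y_L\subset Y_\delta$, where $\delta$ is the class of the multidegree of $L$. The proof also computes the tropical Hodge numbers of the linear system $|\delta|$ and gives $r(\delta)+1=\sum_p h^{p,p}(|\delta|)$; see Proposition~\ref{prop:hodge}.

The upper bounds in both theorems are easy and are proved in Section~\ref{sec:tubes}. For the lower bound in Theorem A, we compare $Y_L$ with a domain of approximate sections in a large projective space. In Section~\ref{sec:approx} we show that the complement of this domain has small index. In Section~\ref{sec:L} we correct approximate sections to true ones. Theorem B is proved in Section~\ref{sec:graph}. Our index and the covering argument come from Lusternik--Schnirelmann theory, as in \cite{FR}, and the vanishing in Proposition~\ref{prop:vanish} is a weight argument in the style of Deligne.

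We do not treat fibers over sheaves that are not invertible. Nor do we treat fibers over orbits of the maximal torus of the Jacobian, where one would expect the rank of Amini and Baker \cite{AB}.

\subsection{Notation and terminology}

The field $K$ is algebraically closed, $B:=\operatorname{Spec}K[[t]]$ and $F:=K((t))$, with $|t|=e^{-1}$. A \emph{smoothing} of a connected projective nodal curve $C$ is a flat projective morphism $\C\to B$ with special fiber $C$, smooth generic fiber and regular total space. We fix a section $\sigma$ and an integer $d\ge1$.

We write $\KK$ for the completed algebraic closure of $F$, and $X:=\C_\KK$. A \emph{large field} is a complete algebraically closed extension $\KK'$ of $\KK$ with value group $\RR_{>0}$. Its valuation ring is denoted by $R'$ and its residue field by $K'$. Every point of a $\KK$-analytic space comes from a point over some large field.

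All edges of $\Gamma$ have length one, and $\tau\colon X^\an\to\Gamma$ is the retraction. The rank $r(\delta)$ is the largest $p$ such that $|\delta-E|\ne\emptyset$ for all effective divisors $E$ of degree $p$ on $\Gamma$. For a graph without loops and a class supported on vertices, this is the rank of \cite{BN}, by \cite{HKN}.

Throughout, $\ell>d$ is a prime different from the characteristic of $K$, and $\Lambda:=\ZZ/\ell$. We identify $\Lambda$ with $\mu_\ell(\KK)$ by choosing a root of unity.

\section{Abel maps and tubes}\label{sec:tubes}

For a $\KK$-analytic space $S$, let $\mathcal R_S$ be the derived direct image of $\Lambda$ from the \'etale site of $S$ to its underlying topological space. For a subset $T\subset S$ we put $H^*(T):=H^*(T,\mathcal R_S|_T)$. This is the \'etale cohomology of $T$ when $T$ is open or a compact analytic domain. We use the following facts from \cite[\S\S4--7]{Be1}.
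\begin{enumerate}
\item[(a)] A projective variety has the same cohomology as its analytification. The cohomology of a compact analytic space does not change on passing to a large field.
\item[(b)] If all geometric fibers of a morphism of compact analytic spaces are closed polydiscs, then it induces an isomorphism on cohomology.
\item[(c)] The K\"unneth formula holds for products of compact analytic spaces.
\end{enumerate}

For $P\in X(\KK)$, let $H_P\subset X^d$ be the sum of the inverse images of $P$ under the $d$ projections. Its class is
\[
h=\sum_{j=1}^d\pr_j^*\eta,
\]
where $\eta\in H^2(X,\Lambda)$ is the class of a point. The divisor $H_P$ comes from the symmetric product $X^{(d)}$, and we also write $h$ for the corresponding class there. Since $\ell>d$, the cohomology of an open subset of $(X^{(d)})^\an$ injects into that of its inverse image in $(X^d)^\an$.

Let $L$ be a line bundle of degree $d$ on $C$. A point $(Q_1,\dots,Q_d)\in X^d(\KK')$ lies over $Y_L$ if $\O(\sum Q_j)$ extends to a line bundle on $\C_{R'}$ with special fiber $L_{K'}$. So $Y_L$ is the inverse image of the residue polydisc of $L$ in $(\Pic^d_X)^\an$. It is open, and it does not change when $L$ is twisted.

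For $\delta\in\Pic^d(\Gamma)$, put
\[
\Pi_\delta:=\{(q_1,\dots,q_d)\in\Gamma^d : q_1+\dots+q_d\in\delta\},\qquad Y_\delta:=(\tau^d)^{-1}(\Pi_\delta).
\]

\begin{Lem}\label{lem:upper}
We have $\ind(Y_L)\le r(L)$ and $\ind(Y_\delta)\le r(\delta)$.
\end{Lem}

\begin{proof}
The class $h^p$ vanishes on the complement of $H_{P_1}\cap\dots\cap H_{P_p}$. So it suffices to find, for $p$ equal to the rank plus one, distinct points $P_i$ such that this intersection misses the set in question.

For $Y_L$, choose $f$ with $h^0(L_f)=p$. Choose distinct smooth points $\ol P_1,\dots,\ol P_p$ of $C$ with $H^0(L_f(-\sum\ol P_i))=0$, and lift them to sections $P_i$. By semicontinuity, a line bundle specializing to $L$ has no nonzero section vanishing at all the $P_i$.

For $Y_\delta$, choose $E=q_1+\dots+q_p$ with $|\delta-E|=\emptyset$. This is an open condition on $E$, so we may take the $q_i$ rational. Then take distinct $P_i\in X(\KK)$ with $\tau(P_i)=q_i$.
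\end{proof}

\begin{Rem}\label{rem:dim}
Let $C=C_1\cup C_2$ have a single node $q$. Suppose that $C_1$ is hyperelliptic of genus at least $2$, that $q$ is not a Weierstrass point of $C_1$, and that $C_2$ has positive genus. Let $L$ restrict to the $\mathfrak g^1_2$ on $C_1$ and to the trivial bundle on $C_2$. The fiber of the second Abel map over $L$ contains a curve. However, the twist of multidegree $(0,2)$ has only one section, so $r(L)=0$.
\end{Rem}

\section{Approximate sections}\label{sec:approx}

In this section and the next we fix $L$ with $r:=r(L)\ge0$, and an extension $\L$ of $L$ to $\C$. Put
\[
T:=1+\sum_{v\in V}\bigl|\deg L|_{C_v}\bigr| ,
\]
and consider the compact polytope
\[
\Phi:=\{f\in\RR^V/\RR \;:\; |f(v)-f(w)|\le T \text{ whenever $v,w$ are adjacent}\}.
\]

Choose sections $P_1,\dots,P_N$ of $\C\to B$ through distinct smooth points of $C$, different from $\sigma(0)$, and put $D:=\sum P_i$. By taking enough points on each component, we can arrange that
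\begin{equation}\label{eq:H1}
H^1(C,\O_C(D))=0\qquad\text{and}\qquad H^1(C,L_f(D))=0
\end{equation}
for all $f\in\ZZ^V$ with class in $\Phi$. Let $C_{v_i}$ be the component meeting $P_i$. Put
\[
H:=H^0(\C_F,\L(D)),\qquad m:=\dim H,\qquad \PP:=(\PP^{m-1}_\KK)^\an,
\]
where $\PP$ is the space of lines in $H\otimes\KK$. The hyperplane class of $\PP$ is again denoted by $h$.

Each component $C_v$ defines a norm $|s|_v:=e^{-\operatorname{ord}_{C_v}(s)}$ on $H$. We extend it to $H\otimes\KK'$ as the maximum of the absolute values of the coordinates in a basis of the unit ball of $H$. This basis reduces to linearly independent rational sections of $L(D)|_{C_v}$. So every nonzero $s\in H\otimes\KK'$ has a nonzero reduction $\ol s_v$ on $C_{v,K'}$. It is well defined up to a scalar and regular away from the nodes of $C$. We put $x_v(s):=\log|s|_v$.

Choose a parameter $z$ along $P_i$ and a trivialization of $\L(D)$ near $P_i$. Then $s$ expands as a power series $s_i(z)$, and the largest absolute value of its coefficients is $|s|_{v_i}$. For $f\in\RR^V$ define
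\[
\|s\|_f:=\max_v e^{-f(v)}|s|_v,\qquad
\kappa(f,s):=\frac{\max_i e^{-f(v_i)}|s_i(0)|}{\|s\|_f}\le 1 .
\]
The function $\kappa$ is continuous on $\Phi\times\PP$. It measures how far $s$ is from being a section of $\L$, in the twist $f$. Fix the constants
\[
\varepsilon_0:=e^{-1/(2|V|)}<\varepsilon:=e^{-1/(3|V|)}<1 .
\]
The domain of \emph{approximate sections} is the compact analytic domain
\[
\PP_\varepsilon:=\{s\in\PP \;:\; |s_i(0)|\le\varepsilon|s|_{v_i}\text{ for all } i\}.
\]
The goal of this section is to show that $h^r\ne0$ on $\PP_\varepsilon$.

We first attach a twist to every section. Define
\[
\psi(s)(v):=\max_{w\in V}\bigl(x_w(s)-T\operatorname{dist}(v,w)\bigr).
\]
This gives a continuous map $\psi\colon\PP\to\Phi$. We have $\psi(s)\ge x(s)$, with equality at some vertex, so $\|s\|_{\psi(s)}=1$.

\begin{Lem}\label{lem:clip}
If $\kappa(\psi(s),s)<1$, then $\psi(s)=x(s)$. In particular, if $\kappa(\psi(s),s)<\varepsilon$, then $s\in\PP_\varepsilon$.
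\end{Lem}

\begin{proof}
Write $\psi$ and $x$ for $\psi(s)$ and $x(s)$. Consider a node with local equation $yy'=t$. Let $y$ be a coordinate on a branch lying in $C_v$, and let the other branch lie in $C_w$. Expand $s=\sum_{j\in\ZZ}a_jy^j$. If $j$ is the order of $\ol s_v$ on the first branch, then $|a_j|=|s|_v$ and $|a_j|e^{-j}\le|s|_w$. Hence $j\ge x_v-x_w$.

Suppose that $\psi(v)=x_v$. The hypothesis implies that $\ol s_v$ vanishes at every point of $D$ on $C_v$. Counting the zeros and poles of $\ol s_v$, we get
\begin{equation}\label{eq:deg}
\sum_{w}(x_v-x_w)\le\deg L|_{C_v},
\end{equation}
where the sum runs over the edges $vw$ at $v$.

Assume that $\psi\ne x$. Among the vertices $u$ with $\psi(u)>x_u$, choose one with $\psi(u)$ maximal. By the definition of $\psi$, it has a neighbor $u'$ with $\psi(u')=\psi(u)+T$. Let $S:=\{v:\psi(v)>\psi(u)\}$. Then $\psi=x$ on $S$, and summing \eqref{eq:deg} over $S$ gives
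\[
\sum_{vw:\ v\in S,\ w\notin S}(x_v-x_w)<T .
\]
Each term is at least $\psi(v)-\psi(w)>0$, and the edge $u'u$ contributes at least $T$. This is a contradiction.
\end{proof}

The next lemma is the only place where the limit rank is used.

\begin{Lem}\label{lem:subspace}
For every $f\in\Phi$ there is a subspace of $H$ of dimension $r+1$ whose nonzero vectors, over any large field, satisfy $\kappa(f,s)<\varepsilon_0$.
\end{Lem}

\begin{proof}
The classes of the numbers $f(v)$ in $\RR/\ZZ$ leave a gap of length at least $1/|V|$. So, after adding a constant to $f$, the function $f_0:=\lfloor f\rfloor$ satisfies
\[
0\le f-f_0\le1-1/|V|.
\]
Since $T$ is an integer, the class of $f_0$ lies in $\Phi$.

The unit ball of $\|\cdot\|_{f_0}$ in $H$ is $H^0(\C,\L(D+\sum f_0(v)C_v))$. By \eqref{eq:H1} it surjects onto $H^0(C,L_{f_0}(D))$. Lift $r+1$ independent elements of the subspace $H^0(C,L_{f_0})$. The lifts are orthonormal for $\|\cdot\|_{f_0}$ over any large field, and their values at the $P_i$ vanish modulo $t$ in this twist. So $\kappa(f_0,s)\le e^{-1}$ on their span. It follows that
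\[
\kappa(f,s)\le e^{-1}e^{1-1/|V|}<\varepsilon_0 . \qedhere
\]
\end{proof}

Put $n:=m-r-1$, and consider the compact set
\[
Z:=\{(f,s)\in\Phi\times\PP \;:\; \kappa(f,s)\ge\varepsilon_0\}.
\]
We write $H^*(Z)$ for its cohomology with coefficients in the inverse image of $\mathcal R_\PP$, and $Z_f\subset\PP$ for its fiber over $f$.

\begin{Lem}\label{lem:fiber}
For each $f\in\Phi$ there is $k\le n$ such that $H^*(Z_f)=\Lambda[h]/(h^k)$.
\end{Lem}

\begin{proof}
By (a) we may work over a large field. Both $\|s\|_f$ and the numerator of $\kappa(f,s)$ are then maxima of absolute values of finitely many linear forms. By the theory of elementary divisors over $R'$, there are coordinates $y_1,\dots,y_m$ and numbers $1\ge\lambda_1\ge\dots\ge\lambda_m\ge0$ such that
\[
\kappa(f,s)=\frac{\max_j\lambda_j|y_j|}{\max_j|y_j|}.
\]
Let $k$ be the number of indices with $\lambda_j\ge\varepsilon_0$. The span of the first $k$ basis vectors meets the subspace of Lemma~\ref{lem:subspace} only in $0$, so $k\le n$.

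If $k=0$, then $Z_f$ is empty. Otherwise $Z_f$ is defined by
\[
|y_j|\le\varepsilon_0^{-1}\max_{i\le k}\lambda_i|y_i|\qquad\text{for all } j>k .
\]
Its projection to $\PP^{k-1}$ has closed polydiscs as fibers and respects $\O(1)$. We conclude by (b).
\end{proof}

So $h^n$ vanishes on every fiber of $Z\to\Phi$. The fibers jump with $f$, and this does not formally imply that $h^n$ vanishes on $Z$. We use weights.

\begin{Prop}\label{prop:vanish}
For all but finitely many $\ell$, we have $h^n=0$ in $H^{2n}(Z)$.
\end{Prop}

\begin{proof}
Fix a basis of $H$. The set $Z$ is defined in terms of finitely many linear forms with coefficients in $F$: those computing the norms $|\cdot|_v$, and the forms $s\mapsto s_i(0)$. A sufficiently small perturbation of these forms changes neither the norms nor the inequality $\kappa\ge\varepsilon_0$. So we may assume that their coefficients lie in $K_0[t,t^{-1}]$, where $K_0\subset K$ is a finitely generated field independent of $\ell$.

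The extension $K_0(\mu_\ell)/K_0$ is cyclic, and its degree tends to infinity with $\ell$. Hence, for large $\ell$, some automorphism $\gamma$ of $K$ over $K_0$ acts on $\mu_\ell$ with order greater than $n$. Let $\gamma$ act on $F$ through the coefficients, and extend it to an isometry of $\KK$.

Then $\gamma$ acts on $\PP$ and on $\mathcal R_\PP$. It preserves $Z$, acting trivially on $\Phi$. The class of $\O(1)$ is invariant with coefficients in $\mu_\ell$. With coefficients in $\Lambda$ we therefore have $\gamma^*h=\chi h$, where $\chi\in\Lambda^\times$ has order greater than $n$.

Consider the Leray spectral sequence of the proper map $Z\to\Phi$. By Lemma~\ref{lem:fiber}, the only nonzero direct images are in degrees $2j$ with $0\le j<n$. The one in degree $2j$ is generated by the global section $h^j$, so $\gamma^*$ acts on it as multiplication by $\chi^j$. Therefore $\prod_{j<n}(\gamma^*-\chi^j)$ annihilates $H^{2n}(Z)$. Applying this operator to $h^n$ gives
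\[
\prod_{j<n}(\chi^n-\chi^j)\cdot h^n=0,
\]
and the scalar is nonzero.
\end{proof}

\begin{Cor}\label{cor:approx}
For all but finitely many $\ell$, we have $h^r\ne0$ in $H^{2r}(\PP_\varepsilon)$.
\end{Cor}

\begin{proof}
The space $\PP$ is covered by the open sets
\[
U_1:=\{s:\kappa(\psi(s),s)<\varepsilon\}\qquad\text{and}\qquad U_2:=\{s:\kappa(\psi(s),s)>\varepsilon_0\}.
\]
The inclusion of $U_2$ in $\PP$ factors through $Z$, by $s\mapsto(\psi(s),s)$. So $h^n$ vanishes on $U_2$, by Proposition~\ref{prop:vanish}.

If $h^r$ vanished on $U_1$, then $h^{n+r}=h^{m-1}$ would vanish on $\PP$, which is false. Finally, $U_1\subset\PP_\varepsilon$ by Lemma~\ref{lem:clip}.
\end{proof}

\section{Fibers over line bundles}\label{sec:L}

\begin{Thm}\label{thm:A}
For all but finitely many $\ell$, we have $\ind(Y_L)=r(L)$.
\end{Thm}

\subsection{Correcting approximate sections}

We turn an approximate section into a true one by changing it slightly and moving the points $P_i$. Let $W$ be the space of triples $(s,\xi,z)$, where $s\in\PP_\varepsilon$, $\xi\in H$ and $z=(z_1,\dots,z_N)$, subject to
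\begin{equation}\label{eq:W}
|\xi|_v\le\varepsilon|s|_v,\qquad |z_i|\le\varepsilon,\qquad (s_i+\xi_i)(z_i)=0\qquad\text{for all $v$ and $i$}.
\end{equation}
Here $s$ and $\xi$ are taken up to a common scalar, so that $\xi$ is a point of the vector bundle $H\otimes\O(1)$ on $\PP_\varepsilon$. Then $W$ is a compact analytic space.

\begin{Prop}\label{prop:hensel}
The geometric fibers of $W\to\PP_\varepsilon$ are closed polydiscs.
\end{Prop}

\begin{proof}
Fix $s\in\PP_\varepsilon(\KK')$ with $\KK'$ large. Choose $c,c_i\in\KK'$ with $|c|=\varepsilon$ and $|c_i|=|s|_{v_i}$, and write $\xi=c\xi'$ and $z_i=cz_i'$. The inequalities in \eqref{eq:W} say that $(\xi',z')$ lies in a unit polydisc of dimension $m+N$, where $\xi'$ is measured by $\|\cdot\|_{x(s)}$.

The equations become $u_i=0$, where
\[
u_i:=\frac{(s_i+c\xi_i')(cz_i')}{c\,c_i}\equiv\frac{s_i(0)}{c\,c_i}+\frac{\xi_i'(0)}{c_i}+\frac{1}{c_i}\frac{ds_i}{dz}(0)\,z_i'\pmod c .
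\]
The coefficients of $u_i$ lie in $R'$, because $s\in\PP_\varepsilon$. So the reductions of the $u_i$ are affine linear. We claim that their linear parts are independent. Granting this, the $u_i$ are part of a system of coordinates on the polydisc, by Hensel's lemma, and the result follows.

Let $k_i\ge1$ be the order of $\ol s_{v_i}$ at $P_i(0)$, and let $I:=\{i:k_i\ge2\}$. If $i\notin I$, then $z_i'$ occurs in the reduction of $u_i$, and in no other. So it suffices to show that the forms $\xi_i'(0)/c_i$ with $i\in I$ have independent reductions.

Let $G$ be the part of $\dv(s)$ lying in the residue discs of the $P_i$. By Weierstrass preparation, $G$ extends to a relative effective Cartier divisor in the smooth locus of $\C_{R'}$, with special fiber $\ol G=\sum k_iP_i(0)$. Both $\ol G$ and $\ol G-\sum_{i\in I}P_i(0)$ contain $D|_C$. By \eqref{eq:H1}, both have vanishing $H^1$.

Hence, for each $j\in I$, there is a section of $\O(\ol G)$ with a pole of order exactly $k_j$ at $P_j(0)$, and of order less than $k_i$ at $P_i(0)$ for the other $i\in I$. It lifts to a section $\varphi\in H^0(\C_{R'},\O(G))$.

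Put $\xi':=\varphi s$. Since $G\le\dv(s)$, we have $\xi'\in H\otimes\KK'$. Moreover $|\xi'|_v\le|s|_v$ for all $v$. The reduction of $\xi_i'(0)/c_i$ is nonzero for $i=j$, and zero for the other $i\in I$. This proves the claim.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:upper}, we may assume that $r=r(L)\ge0$, and we need only show that $h^r\ne0$ on $Y_L$.

Let $(s,\xi,z)\in W$, and let $Q_i$ be the point with coordinate $z_i$ in the residue disc of $P_i$. The section $s+\xi$ is nonzero and vanishes at the distinct points $Q_i$. So
\[
\dv(s+\xi)-\sum_iQ_i
\]
is an effective divisor of degree $d$. This defines a morphism $\beta\colon W\to(X^{(d)})^\an$.

The line bundle of this divisor is $\L(D-\sum Q_i)$, which specializes to $L$. Hence $\beta$ lands in the image $Y_L'$ of $Y_L$ in the symmetric product.

The universal divisor on $X\times W$ is the zero locus of a section of
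\[
\bigl(\L(D)\boxtimes\O(1)\bigr)\Bigl(-\sum Q_i\Bigr).
\]
The $Q_i$ never meet $\sigma$, so this bundle restricts to $\O(1)$ on $\sigma\times W$. Thus $\beta^*h$ is the inverse image of the hyperplane class of $\PP_\varepsilon$.

By Proposition~\ref{prop:hensel} and (b), we have $H^*(W)=H^*(\PP_\varepsilon)$. Corollary~\ref{cor:approx} now gives $\beta^*h^r\ne0$. So $h^r\ne0$ on $Y_L'$, and therefore on $Y_L$.
\end{proof}

\subsection{The special fiber}

Let $\mathcal M$ be a line bundle on $\C$, and let $\ol{\mathcal J}$ be Esteves' compactified Jacobian in the degree of $\mathcal M$. Let $\wt\C^d\to\C^d$ be a proper morphism, with $\wt\C^d$ flat over $B$, which is an isomorphism on generic fibers. Suppose that the Abel map $(Q_j)\mapsto\mathcal M(d\sigma-\sum Q_j)$ extends to a morphism
\[
\ol\alpha\colon\wt\C^d\longrightarrow\ol{\mathcal J}.
\]
We may take the resolution of \cite{ACP} when $C$ has two smooth components, and the closure of the graph in general.

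Let $I$ be an invertible sheaf on $C$ parametrized by $\ol{\mathcal J}$. Put
\[
Y_0:=\ol\alpha^{-1}(I)\qquad\text{and}\qquad L:=\mathcal M(d\sigma)|_C\otimes I^{-1}.
\]
Since $\ol{\mathcal J}$ is separated, $Y_L$ is exactly the set of points reducing into $Y_0$.

For a section $P$ through $C_v$, the divisor $H_P$ extends to a Cartier divisor on $\C^d$, which we pull back to $\wt\C^d$. Its class $h_v\in H^2(Y_0,\Lambda)$ depends only on $v$.

\begin{Cor}\label{cor:special}
Let $p\ge0$. For all but finitely many $\ell$, the following are equivalent.
\begin{enumerate}
\item Every twist of $L$ has at least $p+1$ independent sections.
\item There is a linear form on $H^{2p}(Y_0,\Lambda)$ with value $1$ on every monomial of degree $p$ in the $h_v$.
\item No monomial of degree $p$ in the $h_v$ vanishes on $Y_0$.
\end{enumerate}
\end{Cor}

\begin{proof}
Reduction induces a ring homomorphism $H^*(Y_0,\Lambda)\to H^*(Y_L)$, compatible with Chern classes of line bundles on $\wt\C^d$; see \cite{Be2}. It sends every $h_v$ to $h$. If (1) holds, then Theorem~\ref{thm:A} gives a linear form on $H^{2p}(Y_L)$ with value $1$ on $h^p$. This proves (2), and (2) clearly implies (3).

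Suppose that (1) fails. Choose a twist $L_f$ and distinct smooth points $\ol P_1,\dots,\ol P_p$ with $H^0(L_f(-\sum\ol P_i))=0$, and lift these points to sections $P_i$.

By flatness, a common point of the $H_{P_i}$ on $Y_0$ would be the reduction of a point of $Y_L$. That point would have $p$ coordinates reducing to $\ol P_1,\dots,\ol P_p$, which contradicts semicontinuity. So the corresponding monomial vanishes.
\end{proof}

\section{Fibers over components}\label{sec:graph}

Fix $\delta\in\Pic^d(\Gamma)$ and $0\le p\le d$. Let $\pr\colon\Pi_\delta\to\Gamma^p$ be the projection to the first $p$ factors. Its image is the closed set
\[
Z_p:=\{(q_1,\dots,q_p)\in\Gamma^p \;:\; |\delta-q_1-\dots-q_p|\ne\emptyset\}.
\]
By definition, $Z_p=\Gamma^p$ if and only if $p\le r(\delta)$. The symmetric group $S_{d-p}$ acts on the fibers of $\pr$.

\begin{Lem}\label{lem:acyclic}
Let $\mathcal F$ be a bounded below complex of sheaves of vector spaces on $\Gamma^p$, over a field in which $d!$ is invertible. Then inverse image induces an isomorphism
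\[
H^*(Z_p,\mathcal F)\cong H^*(\Pi_\delta,\pr^{-1}\mathcal F)^{S_{d-p}} .
\]
\end{Lem}

\begin{proof}
Taking invariants is exact, so the right-hand side is the cohomology of $\Pi_\delta/S_{d-p}$. The fibers of the proper map $\Pi_\delta/S_{d-p}\to Z_p$ are nonempty complete linear systems on $\Gamma$.

These are contractible polyhedra, by tropical convexity \cite{HMY}. Explicitly, if $E$ is a member and $E+\dv f$ is another, with $\max f=0$, then the divisors $E+\dv\max(f,-a)$ with $a\ge0$ give a contraction to $E$. The result follows from proper base change.
\end{proof}

Let $\A:=\tau_*\mathcal R_{X^\an}$, the derived direct image. This is a complex on $\Gamma$ with $H^*(\Gamma,\A)=H^*(X,\Lambda)$. The next lemma replaces the fact that, over the complex numbers, the collapse of a surface onto its dual graph has a continuous section.

\begin{Lem}\label{lem:split}
The unit $\Lambda\to\A$ has a left inverse $\rho\colon\A\to\Lambda$ in the derived category.
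\end{Lem}

\begin{proof}
The fibers of $\tau$ are connected, so the cone $\A'$ of the unit has cohomology only in degrees at least $1$. We must show that $\operatorname{Hom}(\A',\Lambda[1])=0$. This holds if $\Lambda$ has an injective resolution of length one on $\Gamma$.

Embed $\Lambda$ in an injective sheaf $\mathcal I$, with quotient $\mathcal Q$. An open subset $U$ of a tree has $H^1(U,\Lambda)=0$, so $\mathcal I(U)\to\mathcal Q(U)$ is onto. Hence $\mathcal Q$ is locally flabby, and so flabby. A flabby sheaf of vector spaces is injective \cite[Exercise II.10]{KS}.
\end{proof}

\begin{Thm}\label{thm:B}
We have $\ind(Y_\delta)=r(\delta)$.
\end{Thm}

\begin{proof}
By Lemma~\ref{lem:upper}, it suffices to show that $h^p\ne0$ on $Y_\delta$ for $0\le p\le r(\delta)$. We may check this over a large field. Then the fibers of $\tau$ are compact analytic domains. By (c) and proper base change,
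\[
H^*(Y_\delta)=H^*(\Pi_\delta,\A^{\boxtimes d}).
\]
Since $\eta^2=0$, we have
\[
h^p=p!\sum_{|J|=p}\ \prod_{j\in J}\pr_j^*\eta .
\]

Apply the morphism
\[
\mathrm{id}^{\boxtimes p}\boxtimes\rho^{\boxtimes(d-p)}\colon\A^{\boxtimes d}\longrightarrow\pr^{-1}\A^{\boxtimes p}.
\]
We have $\rho(1)=1$, while $\rho(\eta)$ lies in $H^2(\Gamma,\Lambda)=0$. So only the term with $J=\{1,\dots,p\}$ survives, and $h^p$ is sent to $p!\,\pr^*(\eta^{\boxtimes p})$.

The class $\eta^{\boxtimes p}$ generates $H^{2p}(\Gamma^p,\A^{\boxtimes p})=H^{2p}(X^p,\Lambda)$. Since $Z_p=\Gamma^p$, Lemma~\ref{lem:acyclic} shows that its inverse image is nonzero.
\end{proof}

We end with the tropical counterpart, which holds on any compact connected metric graph $\Gamma$ with at least one edge. Let $\HH$ be the sheaf of real harmonic $1$-forms on $\Gamma$, that is, of flows satisfying Kirchhoff's law at each point.

The group $S_d$ acts on $(\RR\oplus\HH[-1])^{\boxtimes d}$ with the usual signs. Let $\Omega^p[-p]$ be the summand with exactly $p$ factors $\HH$. Thus $\Omega^p$ is the sheaf of tropical $p$-forms on $\Gamma^d$, in the sense of \cite{IKMZ}. We define
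\[
H^{p,q}(|\delta|):=H^q(\Pi_\delta,\Omega^p)^{S_d}.
\]

\begin{Prop}\label{prop:hodge}
We have $H^{p,q}(|\delta|)\cong H^q(Z_p,\HH^{\boxtimes p})^{S_p}$. Moreover,
\[
\dim H^{p,p}(|\delta|)=\begin{cases}1&\text{if } 0\le p\le r(\delta),\\ 0&\text{otherwise.}\end{cases}
\]
\end{Prop}

\begin{proof}
The equivariant sheaf $\Omega^p$ is induced from the sheaf $\pr^{-1}\HH^{\boxtimes p}$, on which $S_p\times S_{d-p}$ acts. So the first statement follows from Lemma~\ref{lem:acyclic}.

For any subdivision of $\Gamma$ without loops, the cohomology of $\HH$ is computed by the boundary map from real $1$-chains to real $0$-chains. Hence $H^1(\Gamma,\HH)=\RR$, and a generator can be supported at any prescribed point. Therefore $H^p(\Gamma^p,\HH^{\boxtimes p})=\RR$, again with a generator supported at any prescribed point. It is invariant under $S_p$, because each of its factors has total degree $2$. This settles the case $Z_p=\Gamma^p$.

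Suppose that $Z_p\ne\Gamma^p$. The restriction
\[
H^p(\Gamma^p,\HH^{\boxtimes p})\longrightarrow H^p(Z_p,\HH^{\boxtimes p})
\]
is onto, because $\Gamma^p$ has dimension $p$. It is zero, because the generator can be supported outside $Z_p$.
\end{proof}

\end{document}
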